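# Completeness and Bound States for Difference Calogero-Sutherland Systems with Opposite Charges

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We determine the full spectral decomposition of Ruijsenaars' hyperbolic difference operators for any number of particles of two opposite charges. The only bound states are neutral pairs. We obtain an explicit Plancherel formula, prove asymptotic completeness, and compute the scattering in all channels. For a special coupling the masses and amplitudes are those of the solitons, antisolitons and breathers of the quantum sine-Gordon model, as Ruijsenaars conjectured.

## 1. Introduction

The relativistic Calogero-Sutherland systems were designed to describe sine-Gordon solitons as a finite set of particles [18]. In the hyperbolic regime their commuting quantum integrals [15] can be written as

$$\hat H_r=\sum_{|I|=r}\ \prod_{j\in I,\,k\notin I}\frac{\sin\frac\pi b(u_{jk}+g)}{\sin\frac\pi b u_{jk}}\ \exp\Big(a\sum_{j\in I}\frac{\partial}{\partial u_j}\Big),\qquad r=1,\dots,N,\tag{1.1}$$

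where $I\subset\{1,\dots,N\}$ and $u_{jk}=u_j-u_k$. To obtain $m$ antisolitons and $N-m$ solitons at real positions $x_j$, one puts

$$u=ix+\tfrac b2\sigma^\circ,\qquad \sigma^\circ=(1^m,0^{N-m}).\tag{1.2}$$

Let $W$ be the symmetric group and $W^\circ$ the stabilizer of $\sigma^\circ$. The operators are formally self-adjoint in the Hilbert space $\mathcal H$ of $W^\circ$-invariant functions with inner product

$$(f,f')=\frac1{|W^\circ|}\int_{\mathbb R^N} f\overline{f'}\Delta\,dx,\qquad \Delta=\prod_{j\ne k}d(ix_{jk}+\beta_{jk}),\qquad d(z)=\frac{S(z)}{S(z+g)}.$$

Here $\beta_{jk}=\frac b2|\sigma^\circ_j-\sigma^\circ_k|$ and $S$ is the double sine function. We assume throughout that

$$a,b>0,\qquad 0<g<a+\tfrac b2.\tag{1.3}$$

The trigonometric relatives of (1.1) are diagonalized by Macdonald and Koornwinder polynomials, and there completeness comes from triangularity (see van Diejen [7]). For the hyperbolic system with equal charges ($m=0$), Hallnäs and Ruijsenaars constructed the eigenfunctions and found their asymptotics [8, 10]. Belousov, Derkachov, Kharchev and Khoroshkin proved their duality and completeness [1–4].

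Opposite charges can reflect and can bind. Ruijsenaars solved the classical problem in [16]. He conjectured that for $g=b/2$ the quantum system has the bound states and the scattering of the quantum sine-Gordon model [17]. The published quantum results that we know of concern two particles [17, 11], and the Hilbert space theory of [11] treats a sequence of special couplings.

Below we solve the spectral problem for all $N$ and $m$ and all parameters (1.3). A soliton and an antisoliton have one bound state, a *breather*, for each integer $n\ge1$ with

$$z_n=g-na>0 .$$

We prove that the scattering states of solitons, antisolitons and breathers span all of $\mathcal H$, so that no larger bound clusters occur. We also compute all their amplitudes. The precise theorem closes Section 7, and Section 8.1 makes the comparison with the sine-Gordon model.

The main observation is as follows. The operators (1.1) commute with a double affine Hecke algebra whose step size is $b$. The real part of (1.2) is the midpoint of an edge of the alcove of that algebra, and $\Delta$ is essentially Cherednik's weight at this midpoint. The completeness relation for opposite charges can therefore be reached from the one for equal charges by moving contours.

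*Remarks:* i. Besides [5], we draw on several known ideas. The passage to a nonsymmetric self-dual kernel is close to [13]. Bound states are obtained from residues in the spirit of [12]. The triangular bases in Section 5 are familiar from form factor theory [19]. Section 6 is modeled on Harish-Chandra's constant terms. For special couplings the nonrelativistic analogue is the analysis of Oshima and Sekiguchi [14].

ii. A formal difference operator does not single out a domain. As in [3, 11], the self-adjoint operators are defined on wave packets. We do not construct the sine-Gordon field theory; the comparison is with its known spectrum and $S$-matrix [6, 20].

## 2. The wave function for equal charges

Put $g^*=a+b-g$ and $\gamma=\pi g/ab$. Let $\Gamma$ consist of the numbers $la+l'b$ with integers $l,l'\ge0$, counted with multiplicity. The function $S$ is symmetric in $a,b$ and positive on $(0,a+b)$. It has zeros at $-\Gamma$ and poles at $a+b+\Gamma$, and

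$$S(z)=2\sin(\pi z/b)\,S(z+a),\qquad S(z)S(a+b-z)=1 .$$

Let $\Pi$ be an entire function with zeros $g^*+\Gamma$, obtained by translation from a fixed one. Then $d/\Pi$ is holomorphic for $-g<\operatorname{Re}z<a+b$. Uniformly on vertical strips,

$$d(z)=e^{\mp i\gamma(z-g^*/2)}\big(1+O(e^{-\delta|z|})\big),\qquad \operatorname{Im}z\to\pm\infty .\tag{2.1}$$

The letter $\delta$ always denotes a small positive constant. We call $g$ *generic* if $g\notin\mathbb Qa+\mathbb Qb$.

Let $\mu(u)=\prod_{j\ne k}d(u_{jk})$ and $J_1=e^{-2\pi iuv/ab}$, and define

$$J_N(u,v)=\frac{(\sqrt{ab}\,S(g))^{1-N}}{(N-1)!}\int_{i\mathbb R^{N-1}}\frac{e^{-2\pi iv_N(\sum u_j-\sum\zeta_k)/ab}\,\mu(\zeta)\,J_{N-1}(\zeta;v_1,\dots,v_{N-1})}{\prod_{j,k}d(u_j-\zeta_k+g^*/2)}\,|d\zeta| .\tag{2.2}$$

The wave function is $\Phi=(ab)^{-N/2}J_N\prod_{j\neq k}S(g+v_{jk})$. In the notation of [4], $J_N(ix,iy)=\Psi_{y/ab}(x)$. We use four known facts.

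**(A)** $\Phi$ is symmetric in $u$ and in $v$, and $\Phi(u,v)=\Phi(v,u)=\Phi(-u,-v)$. See [1, Thm. 5], [2, Thm. 5] and [4, §3.1].

**(B)** For $g<\min(a,b)$, with $e_r$ the elementary symmetric functions,

$$\hat H_r\Phi=e_r(e^{-2\pi iv_1/b},\dots,e^{-2\pi iv_N/b})\,\Phi ,\tag{2.3}$$

and likewise with $a$ and $b$ interchanged [8, Prop. 6.2].

**(C)** The map $f\mapsto\frac1{N!}\int f(x)\Phi(ix,iy)\mu(ix)\,dx$ is unitary on the symmetric functions in $L^2(\mathbb R^N,\mu)$. See [3] and [4, Thm. 3].

**(D)** Let $g<\min(a,b)$, and let $v$ be imaginary with distinct entries. Then, by [10, Thm. 2.4] and (A),

$$e^{\gamma\sum_{j<k}x_{jk}}\,\Phi(ix,v)=(ab)^{-N/2}\sum_{w\in W}\frac{e^{2\pi x\cdot wv/ab}}{\prod_{j<k}d((wv)_{jk})}+O\big(e^{-\delta\min_j x_{j,j+1}}\big)$$

as $\min_jx_{j,j+1}\to\infty$.

We also need the global analytic structure of $\Phi$. For $N\le3$ it was determined in [9], where Bochner's theorem was used for the same purpose.

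LEMMA 1. *The product $\Phi\prod_{j\ne k}\Pi(u_{jk})\Pi(v_{jk})$ is entire. On each tube $|\operatorname{Re}u|<\rho$, $|\operatorname{Re}v|<\rho'$ one has*

$$|P\,\Phi|\le K\exp\big(C_{\rho'}|u|+C_\rho|v|\big),\tag{2.4}$$

*where $P$ is a product of linear forms that cancels the poles. The dependence on $g$ is holomorphic near $(0,a+b)$, that on $a,b$ is continuous, and the bounds are locally uniform.*

*Proof.* Unfold (2.2) into a multiple integral. For $x\in\mathbb R^l$ and $x'\in\mathbb R^{l-1}$,

$$\sum_{j,k}|x_j-x'_k|-\sum_{j<k}|x_{jk}|-\sum_{j<k}|x'_{jk}|=\int h(h-1)\,dt,\qquad h(t)=\#\{x_j<t\}-\#\{x'_k<t\}.$$

This is at least twice the distance from any $x'_k$ to $[\min x,\max x]$. Let $\operatorname{Re}v$ be small, and let the real parts of all other variables be bounded by $\rho$. By (2.1) the integrand is $G/P$, with $G$ holomorphic and

$$|G|\le K\exp(C|u|+C_\rho|v|-\delta|\zeta|),$$

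where $C,\delta$ do not depend on $\rho$. Here $P$ is a product of forms $\xi-\xi'-\lambda$, with $\xi,\xi'$ among the variables $u,\zeta$ and $\operatorname{Re}\lambda\ne0$.

Consider the integration over one variable $\xi$. Let $P_-$ and $P_+$ collect the factors containing $\xi$ with $\operatorname{Re}\lambda<0$ and $\operatorname{Re}\lambda>0$, respectively. Their resultant $Q$ satisfies $Q/(P_-P_+)=A_-/P_-+A_+/P_+$ with polynomials $A_\pm$. In the term with $P_\mp$, move the contour to $\operatorname{Re}\xi=\pm(\rho-1)$. Each factor of $Q$ is a nonzero constant or a form of the same type as before. So the integral again has the shape $G/P$, on the tube of width $\rho-1$. Repeating this proves (2.4) for small $\operatorname{Re}v$.

By (A), the same holds with $u$ and $v$ interchanged. Bochner's theorem continues $P\Phi$ to the convex hull of the two tubes. Such a continuation preserves sup norms. Applying this to $P\Phi\,e^{(u-u^0)^2+(v-v^0)^2}$, with $u^0,v^0$ imaginary, gives (2.4) in general. All steps are locally uniform in the parameters. In particular (B) extends to all $g$.

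Now let $g<\min(a,b)$, and let $o(\lambda)$ be the order of the pole along $u_{12}=\lambda$. By (2.2), $o(\lambda)=0$ for $|\lambda|<g^*$. Multiply (2.3) for $r=1$ by $\sin(\pi u_{12}/b)$ and inspect it along $u_{12}=\lambda-a$. For $\lambda\ge g^*$ this gives

$$o(\lambda)\le\max\{o(\lambda-a),o(\lambda-2a)\}+\mathbf 1_{\lambda\in g^*+b\mathbb Z}.$$

Since $g^*>a$, induction bounds $o(\lambda)$ by the multiplicity of $\lambda$ in $g^*+\Gamma$. This proves the first assertion for small $g$. It is a statement of divisibility by linear forms, so it extends analytically to all $g$. ∎

Division by a linear form, or by the sine of one, preserves bounds like (2.4) whenever the quotient is holomorphic. We use this without further comment.

## 3. A nonsymmetric kernel

Put $s(z)=\sin(\pi z/a)$, $\tau=e^{\pi ig/a}$ and $c(z)=s(z+g)/s(z)=d(z+b)/d(z)$. With $s_i$ the simple transpositions, define

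$$X_j=e^{2\pi iu_j/a},\qquad T_i=\tau+c(u_{i,i+1})(s_i-1),\qquad(\omega f)(u)=f(u_2,\dots,u_N,u_1-b),$$

$$Y_j=T_{j-1}\cdots T_1\,\omega\,T_{N-1}^{-1}\cdots T_j^{-1},\qquad\tilde\omega=T_{N-1}\cdots T_1X_1 .$$

All of these commute with $\hat H_r$. We write $T_w$ and $\bar T_w$ for the products of the $T_i$ and of the $T_i^{-1}$ along a reduced word of $w$. The following facts are standard [5].

**(H1)** One has $(T_i-\tau)(T_i+\tau^{-1})=0$, $T_iX_iT_i=X_{i+1}$ and $T_iY_iT_i=Y_{i+1}$. The $Y_j$ commute. On symmetric functions, $e_r(Y)$ acts as $\hat H_r$ with $a\leftrightarrow b$ and $u\to-u$.

**(H2)** With $w_0$ the longest permutation, the symmetrizer is

$$\mathsf e=\sum_{w}w\circ\prod_{j<k}c(u_{kj})=\sum_w\tau^{\ell(w_0)-\ell(w)}\bar T_w .$$

Young subgroups have analogous symmetrizers. That of $W^\circ$ is denoted $\mathsf e_\circ$.

**(H3)** For irrational $b/a$, the algebra of these operators has an anti-automorphism that fixes the $T_i$, interchanges $X_j$ and $Y_j$, and sends $\omega$ to $\tilde\omega$.

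**(H4)** Suppose $Y_jF=e^{2\pi iv_j/a}F$ with distinct eigenvalues. We say that $F$ has *weight* $v$. Then $T_wF$ is a sum of eigenfunctions of weights $w'v$ with $w'\le w$ in the Bruhat order. The component of weight $v$ in $\mathsf eF$ is $\prod_{j<k}c(v_{kj})\,F$. The same holds for a Young subgroup if the eigenvalues within each of its blocks are distinct.

A superscript $u$ or $v$ indicates the variable on which an operator acts. By (A), (B) and (H1), we have $p(X^u)\Phi=p(Y^v)\Phi$ and $p(Y^u)\Phi=p(X^v)\Phi$ for symmetric Laurent polynomials $p$.

The Laurent polynomials form a free module over the symmetric ones, with a basis $p_l$. The top divided difference gives a unimodular pairing on this module. Hence the basis $p^l$ dual to $p_l$ for the pairing $\mathsf e(pp')$ has the single denominator $\prod_{j<k}(\tau X_k-\tau^{-1}X_j)$. Every function satisfies $f=\sum_lp^l\,\mathsf e(p_lf)=\sum_lp_l\,\mathsf e(p^lf)$. It follows that

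$$E=\sum_lp^l(X^u)\,p_l(Y^v)\,\Phi\tag{3.1}$$

is the unique function such that $\mathsf e^up(X^u)E=p(Y^v)\Phi$ for all Laurent polynomials $p$. It satisfies (2.3) and (2.4).

LEMMA 2. *One has $E(u,v)=E(v,u)$ and*

$$T_i^uE=T_i^vE,\qquad X_j^uE=Y_j^vE,\qquad Y_j^uE=X_j^vE,\qquad\omega^uE=\tilde\omega^vE .\tag{3.2}$$

*The product $E\prod_{j<k}\Pi(u_{jk})\Pi(b-u_{jk})\Pi(v_{jk})\Pi(b-v_{jk})$ is entire, and it is holomorphic in $g$.*

*Proof.* The first two relations in (3.2) follow from the characterization of $E$. Indeed, $X$ and $Y$ obey the same relations with the $T_i$, and these relations are invariant under reversal.

For the last relation we may assume, by continuity, that $b/a$ is irrational and $g$ is generic. On symmetric functions, $\mathsf e\,p(X)\,\omega$ is a combination, with symmetric Laurent polynomial coefficients, of the operators

$$\sum_jX_j^l\prod_{k\ne j}c(u_{kj})\,e^{-b\partial/\partial u_j},\qquad l\in\mathbb Z .$$

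Each of these is $e_1(Y)$ or a multiple of $[e_1(Y),\sum_jX_j^l]$. So $\mathsf e\,p(X)\,\omega\,\mathsf e$ is a sum of terms $p'(X)e_1(Y)p''(X)\mathsf e$ with $p',p''$ symmetric. Now (H3) gives

$$(\mathsf e\,p(X)\,\omega)^u\Phi=(\mathsf e\,\tilde\omega\,p(Y))^v\Phi .$$

For $F=\omega^uE-\tilde\omega^vE$ this says that $\mathsf e^up(X^u)\,\mathsf e^vF=0$ for all $p$. Thus $\mathsf e^vF=0$. Both terms of $F$ are eigenfunctions of $Y^v$ of weight $(u_2,\dots,u_N,u_1-b)$, so $F=0$ by (H4).

The third relation follows from the first and the last. It gives $\mathsf e^vp(X^v)E=p(Y^u)\Phi$, and hence $E(u,v)=E(v,u)$.

By (3.1), the poles of $E$ in $u$ are at most those of $\Phi$ together with simple poles on $u_{jk}\in g+a\mathbb Z$, $j<k$. By the last relation in (3.2), the set of polar hyperplanes in $u$ is invariant under $\omega$. A pole at $u_{jk}=g+na$ with $n\ge0$ would therefore produce one at $u_{j'k'}=b-g-na$ for some $j'<k'$. For generic $g$ this is impossible, since $b-g-na<g^*$. The remaining poles are the zeros of $\Pi(u_{jk})\Pi(b-u_{jk})$. This extends to all $g$ by analyticity, and to $v$ by symmetry. ∎

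We note two consequences. First, (3.2) trades any of our operators in $u$ for one in $v$, and conversely. So applying them to $E$ never creates new poles.

Second, if the resulting function is symmetric in $u_j,u_k$, then $\Pi(b-u_{jk})$ may be replaced by $\Pi(u_{kj})$, and likewise for $v$. Indeed, for generic $g$ the zeros of $\Pi(z)$ and $\Pi(b-z)$ lie in the disjoint sets $\mp g+a\mathbb Z+b\mathbb Z$, which $z\to-z$ interchanges. Other $g$ follow by continuity.

## 4. Eigenfunctions and eigenvalues

For $\sigma\in W\sigma^\circ$, let $w$ be the shortest permutation with $\sigma=w\sigma^\circ$. Define

$$\psi_\sigma=\tau^{m(N-m)/2}e^{\pi i\sigma\cdot v/a}\,\bar T_w^v\,\mathsf e_\circ^uE=\tau^{m(N-m)/2}e^{\pi i\sigma\cdot v/a}\,(\mathsf e_\circ\bar T_{w^{-1}})^uE .\tag{4.1}$$

These are $W^\circ$-invariant solutions of (2.3). The product $\psi_\sigma\prod_{j\ne k}\Pi(ix_{jk}+\beta_{jk})$ is entire in $x$. Since $b/2<g^*$, there are no poles at real $x$.

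Put $z=v_{i,i+1}$. If $\sigma_i=\sigma_{i+1}$, then $T_i^v\psi_\sigma=\tau\psi_\sigma$, so $\psi_\sigma(s_iv)=\psi_\sigma(v)$. Otherwise the formula $T_i^{\pm1}=c(z)s_i-e^{\mp\pi iz/a}s(g)/s(z)$ gives

$$\psi_\sigma(s_iv)=\frac{s(g)\,\psi_\sigma(v)+s(z)\,\psi_{s_i\sigma}(v)}{s(z+g)} .\tag{4.2}$$

This exchange matrix has eigenvalues $r_\pm(z)=(s(g)\pm s(z))/s(z+g)$. It is unitary for imaginary $z$.

Since $0<z_n<b/2$, Lemma 2 allows at most a simple pole at $z=z_n$. For generic $g$, the vector $\psi(s_iv)$ is regular there. Moreover $r_\epsilon(z_n)=0$ exactly when $\epsilon=(-1)^{n-1}$. Hence the residues at $z=z_n$ satisfy

$$\operatorname{Res}\psi_{\cdot00\cdot}=\operatorname{Res}\psi_{\cdot11\cdot}=0,\qquad\operatorname{Res}\psi_{\cdot01\cdot}=(-1)^{n-1}\operatorname{Res}\psi_{\cdot10\cdot}.\tag{4.3}$$

By continuity this holds for all $g$.

A *word* $\kappa$ is a sequence of $r$ letters, each of which is $0$ (a soliton), $1$ (an antisoliton) or $[n]$ with $z_n>0$ (a breather). We require that replacing every $[n]$ by $1,0$ produces some $\sigma\in W\sigma^\circ$. The letters then cut $\{1,\dots,N\}$ into blocks $A$ of size one or two. We write $j\prec k$ if the block of $j$ precedes that of $k$.

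Give the blocks distinct real *rapidities* $y_A$. Let $v(\kappa,y)$ have the entry $iy_A$ on a single block, and the entries $(iy_A+z_n/2,\ iy_A-z_n/2)$ on a block $[n]$. Our eigenfunctions are

$$\Psi_\kappa(x,y)=\prod_{j\prec k}d(v_{jk})\prod_{[n]\text{ in }\kappa}\big(\nu_n^{1/2}\operatorname{Res}\big)\ \psi_\sigma\Big|_{v=v(\kappa,y)},\qquad\nu_n=\frac{4\pi^2}a\,\frac{S(z_n)\,S(b-z_n)}{S(z_n+g)\,S(na)} .\tag{4.4}$$

By (1.3) all four arguments of $S$ lie in $(0,a+b)$, so $\nu_n>0$. The eigenvalue of $\hat H_r$ on $\Psi_\kappa$ is the real number $e_r(e^{-2\pi iv/b})$ with $v=v(\kappa,y)$. Together these eigenvalues determine $v$ up to order.

Next we exchange two adjacent letters with rapidities $y,y'$. Put $z=i(y-y')$ and

$$U(z)=\frac{d(-z)}{d(z)},\qquad U_n(z)=\frac{U(z+z_n/2)\,U(z-z_n/2)}{c(z-z_n/2)} .$$

For $\{\epsilon,\epsilon'\}=\{0,1\}$ one has

$$\begin{aligned}
\Psi_{\epsilon\epsilon}(y',y)&=U(z)\,\Psi_{\epsilon\epsilon}(y,y'),\\
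\Psi_{\epsilon\epsilon'}(y',y)&=U(z)\,\frac{s(g)\Psi_{\epsilon\epsilon'}(y,y')+s(z)\Psi_{\epsilon'\epsilon}(y,y')}{s(z+g)},\\
\Psi_{\epsilon[n]}(y',y)&=U_n(z)\,\Psi_{[n]\epsilon}(y,y'),\\
\Psi_{[n'][n]}(y',y)&=U_n(z+z_{n'}/2)\,U_n(z-z_{n'}/2)\,\Psi_{[n][n']}(y,y').
\end{aligned}\tag{4.5}$$

The first two lines restate the relations for $\psi$. For the third, move $v_3$ past a bound pair $(v_1,v_2)$. By (4.2) and (4.3),

$$\operatorname{Res}\psi_{110}(v_3,v_1,v_2)=\operatorname{Res}\psi_{101}(v_1,v_2,v_3)/c(v_{23}).$$

The same holds with $0$ and $1$ interchanged, and (4.3) then gives the third line. The fourth follows by doing this twice. All the exchange matrices (4.5) are unitary, because $c(z-z_n/2)=(-1)^ns(z+z_n/2)/s(z-z_n/2)$.

Finally we fix an energy $\mathcal E=\sum_jh(v_j)$, where either $h(v)=\cos(2\pi v/b)$ or $h(v)=-v^2$. The *velocity* $|A|^{-1}\partial\mathcal E/\partial y_A$ of a block is a strictly increasing function of $y_A$. For the second choice of $h$ it equals $2y_A$. Let $\Omega_+$ be the set of $(\kappa,y)$ whose velocities decrease along the word, and $\Omega_-$ the set where they increase. Both carry the measure $dy$.

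## 5. Completeness

We use the bilinear form

$$\langle f,f'\rangle=\int_{\mathbb R^N}(ff'\nabla)(ix)\,dx,\qquad\nabla=\mu\prod_{j<k}c(u_{kj})=\prod_{j<k}d(u_{jk})\,d(b-u_{jk}).$$

The weight $\nabla$ is $\omega$-invariant. It is holomorphic over the closed alcove $0\le\operatorname{Re}u_{jk}\le b$ $(j<k)$. Also $c(u_{i,i+1})\nabla$ is $s_i$-invariant. So, for decaying functions that are holomorphic over the alcove, $X_j$ and $T_i$ are symmetric and $\omega$ has transpose $\omega^t=\omega^{-1}$.

Put $f^\dagger(u)=\overline{f(-\bar u_N,\dots,-\bar u_1)}$. Conjugation by $\dagger$ sends $X_j,T_i,\omega$ to $X_{N+1-j},T_{N-i}^{-1},\omega^{-1}$. It therefore sends $Y_j$ to $Y^t_{N+1-j}$.

Our test functions are polynomials in $u$ multiplied by

$$e^{u\cdot u}\prod_{j\ne k}\ \prod_{|l|,|l'|,|l''|\le L}(u_{jk}+la+l'b+l''g)^L .$$

Only finitely many operators will be applied to them. We fix $L$ so large that the resulting functions are holomorphic, and cancel all poles of $E$ and $\nabla$ in $u$, on a tube containing every contour used. Contours in $u$ may then be moved freely.

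The transform $\hat f(v)=\langle f,E(\cdot,v)\rangle$ has at most the poles of $E$. By (3.2) it turns $T_i,X_j,\omega^{-1},Y_j^t$ into $T_i,Y_j,\tilde\omega,X_j$. Apply the last rule to high positive and negative powers of $Y_j^t$, and use (2.4). For large $L$, this shows that $\hat f$ decays at any prescribed exponential rate on any prescribed tube.

*Step 1: small $g$.* For $g<a$ the transforms are holomorphic over the alcove. We claim that

$$\langle\hat f,\hat f'^\dagger\rangle=\langle f,f'^\dagger\rangle .\tag{5.1}$$

It suffices to take $f=p(X)f_0$ and $f'=p'(X)f_0'$ with $f_0,f_0'$ symmetric. Put $q=\mathsf e(pp'^\dagger)$. Then (C) gives

$$\langle\hat f,\hat f'^\dagger\rangle=\big\langle(pp'^\dagger)(Y)\hat f_0,\hat f_0'^\dagger\big\rangle=\frac1{N!}\int\widehat{qf_0}\ \overline{\hat f_0'}\,\mu=\frac1{N!}\int qf_0\overline{f_0'}\,\mu=\langle f,f'^\dagger\rangle .$$

*Step 2: the midpoint.* From now on $f,f'$ are $W^\circ$-invariant. Put

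$$\varphi_\sigma(v)=\frac1{|W^\circ|}\int f\psi_\sigma\Delta\,dx=\tau^{m(N-m)/2}e^{\pi i\sigma\cdot v/a}\,\bar T_w\hat f ,$$

and define $\varphi'_\sigma$ from $f'$ in the same way. The second equality holds because, on the plane (1.2), $\nabla$ is $\Delta$ times the product of the $c(u_{kj})$ over pairs $j<k$ of equal charge.

On that plane $\omega^mf'^\dagger=\overline{f'}$. Let $\sigma^\bullet=(0^{N-m},1^m)$, with shortest permutation $w$. From (H1) and the braid relations, $\tilde\omega^m=T_wX^{\sigma^\circ}=X^{\sigma^\bullet}\bar T_w$. So (5.1) gives

$$\mathsf e_\circ(1)\,(f,f')=\langle\omega^{-m}f,f'^\dagger\rangle=\langle\tilde\omega^m\hat f,\hat f'^\dagger\rangle=\langle\varphi_{\sigma^\bullet},\varphi'^\dagger_{\sigma^\circ}\rangle .$$

We symmetrize over the stabilizer of $\sigma^\bullet$ and cancel the constant $\mathsf e_\circ(1)$, which is nonzero for small $g$. After a contour shift inside the alcove we obtain

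$$(f,f')=\frac1{|W^\circ|}\int_{\operatorname{Re}v=\frac b2(1^{N-m},0^m)}\mathcal I(v)\,|dv|,\qquad\mathcal I=\varphi_{\sigma^\bullet}\,\varphi'^\dagger_{\sigma^\circ}\,\mu\prod_{j\le N-m<k}c(v_{kj}).\tag{5.2}$$

Since $b/2<g^*$, no pole meets this contour anywhere in the range (1.3). Both sides are real-analytic in $g$, so (5.2) holds in the whole range.

*Step 3: residues.* Choose $\vartheta$ with $\max(0,g-a)<\vartheta<\min(g,b/2)$. Without crossing poles, we move the first $N-m$ variables to real part $\vartheta/2$ and the others to $-\vartheta/2$. Consider the box between this position and $\operatorname{Re}v=0$.

Over this box $\mathcal I$ has no poles between variables of the same group. It is moreover divisible by $s(v_{jk})$ for such pairs, because $S(z)S(-z)=-4s(z)\sin(\pi z/b)$.

Between the two groups, each of the first two factors of $\mathcal I$ has at most simple poles at $v_{jk}=g-na$. The weight $d(b-v_{jk})$ vanishes there. If $g-na=0$, the weight $d(v_{jk})$ vanishes as well and no pole remains. Thus $\mathcal I$ is a holomorphic function times

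$$\prod_{j<k,\text{ same group}}s(v_{jk})\Big/\prod_{j\le N-m<k}s(v_{jk}-g).$$

This quotient is a Cauchy-Vandermonde determinant. In each term of its expansion the denominators involve disjoint pairs $(j,k)$. We may therefore apply the one-variable residue theorem to each such pair separately. Collecting the terms again gives

$$(f,f')=\sum_{l\ge0}\frac{(2\pi)^l}{l!\,(N-2l)!}\sum_{n_1,\dots,n_l}\int_{\mathbb R^{N-l}}\sum_I\operatorname{Res}\,\mathcal I(v_I,v_{I^c})\,dy .\tag{5.3}$$

The residue is taken at $v_{12}=z_{n_1},\dots,v_{2l-1,2l}=z_{n_l}$, and $v$ is parametrized by rapidities as in Section 4. The set $I$ has $N-m$ elements and contains $1,3,\dots,2l-1$ but none of $2,4,\dots,2l$. Each $I$ contributes the same integral. The prefactor comes from the $l!\binom ml\binom{N-m}l$ choices of $l$ pairs.

*Step 4: positivity.* Write $F^*(v)=\overline{F(-\bar v)}$. We claim that

$$\sum_{|I|=N-m}\mathcal I(v_I,v_{I^c})=\mu(v)\sum_\sigma\varphi_\sigma(v)\,\varphi'^*_\sigma(v).\tag{5.4}$$

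It suffices to take $v$ imaginary. By the exchange relations, $\varphi'_{\sigma^\circ}(v_{I^c},v_I)$ is the inner product of the vector $\varphi'(v)$ with a certain vector $\ell_I$. Similarly $\varphi_{\sigma^\bullet}(v_I,v_{I^c})$ is the inner product of $\varphi(v)$ with a vector $\ell'_I$.

By unitarity, the inner product of $\ell_I$ with $\ell'_{I'}$ is the $(\sigma^\bullet,\sigma^\circ)$ entry of the exchange matrix that takes $(v_{I^c},v_I)$ to $(v_{I'},v_{I'^c})$. The order inside $I'$ and $I'^c$ does not affect this entry. Hence at most $m(N-m)$ adjacent exchanges are needed, and fewer unless $I'=I$. On the other hand, turning $\sigma^\circ$ into $\sigma^\bullet$ takes $m(N-m)$ exchanges. The entry is therefore $\delta_{II'}\prod_{j\in I,k\notin I}c(v_{kj})^{-1}$. Expanding in these dual bases proves (5.4).

Let $g$ be generic. The sets $I$ omitted in (5.3) then give no residue, so the integrand is the residue of (5.4). Consider one pair, with $z=v_{12}$. By (4.3), only the eigenspace $\epsilon=(-1)^{n-1}$ of the exchange matrix contributes. On it $\varphi'^*(v)=r_\epsilon(z)\varphi'^*(s_1v)$. The residue of $\varphi'^*(s_1v)$ is the complex conjugate of that of $\varphi'(v)$. The pair thus contributes $\operatorname{Res}\varphi_{10}\,\overline{\operatorname{Res}\varphi'_{10}}$ times

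$$4\pi\,r_\epsilon'(z_n)\,d(z_n)\,d(-z_n)=\nu_n .$$

Here we used $r'_\epsilon(z_n)=\epsilon\pi/(2a\,s(g))$ and $d(-z_n)=2\epsilon\, s(g)S(b-z_n)/S(na)$. The remaining factors of $\mu$ multiply to $|\prod_{j\prec k}d(v_{jk})|^2$.

This evaluation of the integrand of (5.3) extends to all $g$ by continuity. Using the unitarity of (4.5) to reorder the letters, we arrive at the completeness relation

$$\|f\|^2=\int_{\Omega_\pm}|(f,\Psi_\kappa(\cdot,y))|^2\,dy .\tag{5.5}$$

The integral includes the sum over $\kappa$. We have proved (5.5) when $\bar f$ is a test function, and such $f$ are dense. Hence

$$(\mathcal F_\pm f)(\kappa,y)=(f,\Psi_\kappa(\cdot,y))$$

extends to an isometry $\mathcal H\to L^2(\Omega_\pm)$.

Suppose $\phi\in L^2(\Omega_\pm)$ is supported in a compact set of distinct rapidities. Pairing with test functions shows that $\mathcal F_\pm^*\phi=\int\phi\,\Psi_\kappa\,dy$. We call such functions *wave packets*.

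## 6. Asymptotics

Write $x=\operatorname{Im}u$. We call a meromorphic function $F(u)$ *tempered* if, on every tube $|\operatorname{Re}u|<\rho$,

$$|P(u)F(u)|\le K_\varepsilon\exp\Big(\varepsilon|x|-\gamma\sum_{j<k}|x_{jk}|\Big)\tag{6.1}$$

for all $\varepsilon>0$. Here $P$ is some product of forms $u_{jk}-\lambda$. The operators $T_i^{\pm1}$ and $\omega^{\pm1}$ preserve this property.

Let $E_\kappa$ be the residue of $E$ at $v(\kappa,y)$, taken as in (4.4). Let $\mathcal M$ be the span of the functions $\bar T_wE_\kappa$. It is stable under the $T_i$ and $\omega$.

LEMMA 3. *Wave packets are tempered. For almost all $y$, so is every element of $\mathcal M$.*

*Proof.* Suppose that $|PF|\le K_\rho e^{C|u|}$ on every tube, with $C$ independent of $\rho$. Suppose also that $PF\exp(\gamma\sum|x_{jk}|-\varepsilon|x|)$ is square integrable on (1.2) for all $\varepsilon>0$. We show that $F$ is tempered.

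The function $\exp(\gamma\sum|x_{jk}|)$ is a maximum of $N!$ exponentials of linear forms. Multiply $PF$ by one of these and by a Gaussian centered at $x^0$. The $L^2$ norm of the product on a plane $\operatorname{Re}u=\text{const}$ is log-convex in $\operatorname{Re}u$. It is $O(e^{\varepsilon|x^0|})$ on (1.2), and $O(e^{C'|x^0|})$ at any distance $\rho_1$ from (1.2). So at distance $\rho$ it is $O(e^{(\varepsilon+C'\rho/\rho_1)|x^0|})$. Taking $\rho_1$ large and using the mean value inequality gives (6.1).

By (2.4) and (5.5), this applies uniformly to the wave packets with $\|\phi\|\le1$ and support in a fixed compact set. Taking the supremum over $\phi$, we get the bound (6.1) for the local $L^2(dy)$ norm of $\Psi_\kappa$. By Fubini's theorem, $\Psi_\kappa(\cdot,y)$ satisfies our two hypotheses for almost all $y$. So it is tempered.

Now reorder $v(\kappa,y)$ to a vector $v'$ whose first $m$ entries contain the first member, but not the second, of each pair. By (3.2),

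$$E(u,s_iv)=\big(1+(T_i^u-\tau)/c(v_{i,i+1})\big)E(u,v),$$

and this operator is invertible for entries from different blocks. So $\operatorname{Res}E(\cdot,v')$ generates $\mathcal M$. By (H4) it is obtained from $\operatorname{Res}\psi_{\sigma^\circ}(\cdot,v')$ by applying a polynomial in $Y$. By (4.2) and (4.3), this last function is a combination of functions $\Psi$. ∎

Fix a word $\kappa$ with at least two letters, and let $W_\kappa$ be the Young subgroup of its blocks. Put

$$\mathcal C=\{x:\ x_j>x_k\text{ for }j\prec k\},\qquad\Theta(u)=\exp\Big(i\gamma\sum_{j\prec k}u_{jk}\Big).$$

We write $F\equiv0$ if (6.1) holds with some $\varepsilon<0$ on each tube and each closed subcone of $\mathcal C$.

Let $1_A$ be the indicator vector of a block. A *wave* of frequency $(k_A)$, with $k_A$ real, is a function $B$ such that $B(u+\zeta1_A)=e^{2\pi\zeta k_A/ab}B(u)$ for all blocks $A$.

We work with the commuting operators

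$$Y_j^+=T_{w_0}^{-1}Y_{N+1-j}T_{w_0}=T_{j-1}^{-1}\cdots T_1^{-1}\,\omega\,T_{N-1}\cdots T_j .$$

As $\operatorname{Im}u_{i,i+1}\to\mp\infty$, the operator $T_i^{\pm1}$ tends to $\tau^{\pm1}s_i$ at an exponential rate. Follow the variable $u_j$ through the product. For tempered $F$ this gives

$$Y_j^+F\equiv\Theta\,Y^+_{j,A}\,\Theta^{-1}F,\tag{6.2}$$

where $Y^+_{j,A}$ is the corresponding operator of the block $A\ni j$ alone. The product of the $Y_{j,A}^+$ over $j\in A$ is the translation by $-b1_A$.

LEMMA 4. *Let $F$ be a tempered eigenfunction of $Y^+$ of weight $v$. Then $F\equiv\Theta B$ for a wave $B$, possibly zero, of frequency $(\sum_{j\in A}\operatorname{Im}v_j)$.*

*Proof.* Divide $F$ by $\Theta$ and by a plane wave of this frequency. By (6.2), the quotient $f$ satisfies $f(u-b1_A)=\lambda_Af(u)$ up to an exponentially small error, with $|\lambda_A|=1$. We integrate $f(u+\zeta1_A)$ against a kernel around the rectangle $|\operatorname{Re}\zeta|\le b/2$, $|\operatorname{Im}\zeta|\le\delta|x|$.

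If some $\lambda_A\ne1$, use the kernel $e^{i\theta\zeta/b}/\sin(\pi\zeta/b)$ with $e^{i\theta}=-\lambda_A$ and $|\theta|<\pi$. The long sides cancel up to an exponentially small error, and the short sides are exponentially small. Hence $F\equiv0$.

If all $\lambda_A=1$, the kernel $1/\sin^2(\pi\zeta/b)$ shows in the same way that the derivative of $f$ along each $1_A$ is exponentially small. So $f$ converges exponentially fast as the blocks separate. Its limit is invariant under block translations. ∎

By (H4), $\mathcal M$ is spanned by eigenfunctions of $Y^+$ whose weights are permutations of $v$. (If $g\in a\mathbb Z$, the eigenvalues in a pair coincide. But then $T_i=\tau s_i$ and the statement is trivial.) So every $F\in\mathcal M$ is $\equiv$ to $\Theta$ times a finite sum of waves.

Let $\Lambda F$ be the wave in this sum whose frequency is that of $v$ itself. For almost all $y$, only the weights in $W_\kappa v$ contribute to it. The map $\Lambda$ commutes with the $T_i$ of $W_\kappa$ and turns $Y_j^+$ into $Y^+_{j,A}$. Also $\Lambda F$ is a limit of combinations of block translates of $\Theta^{-1}F$. It therefore inherits the symmetry and regularity of $F$ inside the blocks.

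LEMMA 5. *For almost all $y$ one has $\Lambda\bar T_wE_\kappa=0$ for $w\notin W_\kappa$, and*

$$\Lambda E_\kappa=\prod_{j\prec k}\frac1{\tau\,d(v_{jk})}\ \prod_AE_{\kappa_A}(u_A,v_A),$$

*where $E_{\kappa_A}$ is the one- or two-particle function of the letter $\kappa_A$.*

*Proof.* We first prove the same formulas with $E$ in place of its residues, for small $g$ and almost all imaginary $v$. We keep the blocks of $\kappa$. Lemma 3 for words without breathers shows that $\Lambda$ is defined in this setting.

*(a) The function $\Phi$.* We claim that

$$\Lambda\Phi=\prod_{j\prec k}d(v_{jk})^{-1}\prod_A\Phi(u_A,v_A).$$

We use induction on the number of pairs. Without pairs this is (D).

Otherwise let $D$ be the difference of the two sides, and split one pair $\{j,j+1\}$. Compare the two expansions of $\Phi$ on the resulting smaller cone, using the induction hypothesis and (D) for two particles. Separating frequencies by block translations, we find $\Theta D\equiv0$ on that cone.

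Fix the internal variables of the other pairs, and regard $D$ as a function of $z=u_{j,j+1}$. It is even and holomorphic for $|\operatorname{Re}z|\le b$. By the previous paragraph it is $O(e^{-(\gamma+\delta)|z|})$ there. By (6.2),

$$c(z)D(z+b)+c(-z)D(z-b)=2\cos(\pi v_{j,j+1}/a)\,D(z).$$

A contour shift over $b$ shows that such solutions with different eigenvalues are orthogonal for the weight $d(z)d(-z)$. By separability, $D=0$ outside a countable set of values of $v_{j,j+1}$. Doing this for a countable dense set of the other internal variables proves the claim.

*(b) The function $E$.* We have $\bar T_w=T_{w_0}^{-1}T_{w_0w}$. By (H4), $\bar T_wE$ therefore has $Y^+$-weights $w'v$ with $w'\ge w$. This gives $\Lambda\bar T_wE=0$ for $w\notin W_\kappa$.

For the longest element $w$ of $W_\kappa$, only $w'=w$ survives under $\Lambda$. Hence $\Lambda E$ has weight $v$ for the operators $Y_j$ of the individual blocks. By (H2), $\Lambda\Phi=\tau^{\#\{j\prec k\}}\,\mathsf e_\kappa\Lambda E$, where $\mathsf e_\kappa$ is the symmetrizer of $W_\kappa$. By (H4) an eigenfunction of generic weight is determined by its symmetrization. So (a) gives the formula for $\Lambda E$.

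*(c) Continuation in $v$ and $g$.* Fix an integer vector $\alpha\in\mathcal C$ that is constant on blocks, and a point $u$ with distinct imaginary parts. Let $F(t)$ be the vector with entries $(\Theta^{-1}\bar T_wE)(u+it\alpha,v)$, multiplied by the entire factor in $v$ from Lemma 2.

The operators $T_i$ and $\omega$ act on the vector $(\bar T_wE)_w$ by matrices that are independent of $u$ and holomorphic in $(v,g)$. Moreover $s_i=1+c(u_{i,i+1})^{-1}(T_i-\tau)$. Write the block translations as words in $\omega$ and the $s_i$, as in the derivation of (6.2). This gives

$$F(t+ib)=\sum_{l\ge0}K_l\,e^{-2\pi lt/a}F(t)$$

for large $\operatorname{Re}t$. Here $K_0$ is the matrix of $(Y^+)^\alpha$, with eigenvalues $e^{2\pi i\,w\alpha\cdot v/a}$.

By (2.4), the Laplace transform $\mathcal L(\eta)=\int_{t_0}^\infty e^{-\eta t}F(t)\,dt$ converges for large $\operatorname{Re}\eta$. It satisfies

$$(e^{ib\eta}-K_0)\,\mathcal L(\eta)=\text{entire}+\sum_{l\ge1}K_l\,\mathcal L(\eta+2\pi l/a).$$

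So $\mathcal L$ is jointly meromorphic in $(\eta,v,g)$. Its poles lie on a locally finite family of hyperplanes $\eta=2\pi\,w\alpha\cdot v/ab+\text{const}$.

For small $g$ and almost all imaginary $v$, the pole at $\eta=2\pi\alpha\cdot v/ab$ is at most simple, and its residue is given by (b). By analytic continuation this holds along the whole hyperplane.

For almost all $y$, no other hyperplane of the family meets this one at $v(\kappa,y)$. Indeed, if $(w\alpha-\alpha)\cdot v(\kappa,y)$ is independent of $y$, then $\alpha$ is the block average of $w\alpha$. The two vectors have equal norms, so $w\alpha=\alpha$.

We may therefore specialize the residue to $v=v(\kappa,y)$. By Lemma 4, the residue at this point computes $\Lambda\bar T_wE_\kappa$. ∎

We now translate Lemma 5 to $\Psi_\kappa$. Let $\sigma=w\sigma^\circ$ belong to $\kappa$, and relabel the particles so that $u=ix+b\sigma/2$. This replaces $\psi_\sigma$ by $w\psi_\sigma$. No inversion of $w$ lies inside a block, so $wF\equiv\tau^{\ell(w)}\bar T_wF$ for tempered $F$.

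The coefficient of $1$ in $\bar T_{w'}\bar T_{w''}$ is $\delta_{w'w'',1}$. It follows that the part of $\bar T_w\mathsf e_\circ\bar T_{w^{-1}}$ supported on $W_\kappa$ is the scalar $\tau^{\ell(w_0)-m(N-m)}$. If $\kappa$ contains $l$ breathers, then

$$\Theta(u)=\tau^{(m(N-m)-l)/2-\ell(w)}\,\Theta(ix).$$

Inserting all this into (4.1) and (4.4), we are left with one factor $\tau^{1/2}$ for each pair. This is just the factor in the two-particle function. Hence, on $\mathcal C$,

$$\Psi_\kappa(x,y)\equiv e^{-\gamma\sum_{j\prec k}x_{jk}}\Big(\prod_A\Psi_{\kappa_A}(x_A,y_A)+\text{waves of other frequencies}\Big).\tag{6.3}$$

For a single particle of either charge, $\Psi=(ab)^{-1/2}e^{2\pi ixy/ab}$.

## 7. Unitarity and scattering

We first show that $\hat H_r$ is symmetric on wave packets $f,f'$. Let $\Delta_I$ be the product of the factors of $\Delta$ that do not link $I$ with its complement. Put $\chi=\prod_j1/\cosh(\varepsilon x_j)$ and

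$$f_I(x)=f(x-\tfrac{ia}21_I)\prod_{j\in I,\,k\notin I}d(ix_{jk}+\beta_{jk}+\tfrac a2).$$

In the term $I$ of $\hat H_r$, shift $x$ to $x+i\theta1_I$ with $0\le\theta\le a/2$. The linking weights become $d(ix_{jk}+\beta_{jk}+a-\theta)$ and $d(ix_{kj}+\beta_{jk}+\theta)$. They are holomorphic, and their zeros cancel the poles of $f$ and of $\overline{f'}$, respectively. Lemma 3 controls the tails. Thus

$$\int\chi\,(\hat H_rf)\,\overline{f'}\,\Delta\,dx=\sum_{|I|=r}\int\chi(x+\tfrac{ia}21_I)\,f_I\,\overline{f'_I}\,\Delta_I\,dx .$$

As $\varepsilon\to0$, the ratio $\chi(x+\frac{ia}21_I)/\chi(x)$ tends to $1$ uniformly. The left side stays bounded, because $\hat H_rf$ is again a wave packet. Taking $f'=f$ shows that $f_I\in L^2(\Delta_I\,dx)$. In the limit the right side is a Hermitian form, which proves the symmetry.

The functions $\phi$ that define wave packets form a core for multiplication by each eigenvalue. So the projection $\mathcal F_\pm\mathcal F_\pm^*$ commutes with all bounded functions of the eigenvalues. In particular it commutes with $e^{it\mathcal E}$.

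Next we normalize the breathers. Let $N=2$ and $m=1$. The translation covariance of (2.2) passes to $E$, so that

$$\Delta^{1/2}\Psi_{[n]}=(2/ab)^{1/2}\,e^{2\pi iy(x_1+x_2)/ab}\,b_n(x_{12})$$

for some function $b_n$. On the channel $[n]$, the projection $\mathcal F_\pm\mathcal F_\pm^*$ is the scalar $\int|b_n|^2$. This number is therefore $0$ or $1$.

Suppose that $b_n=0$. Then $E$ is regular at $v_{12}=z_n$. Since $\Phi(u;v_2,v_1-b)=(\mathsf e\,\tilde\omega)^uE(u,v)$, fact (A) shows that $\Phi$ is regular at $u_{12}=g^*+(n-1)a$. At this point, however, the contour in (2.2) is pinched by $n$ pairs of simple poles, located at $\zeta=u_2+g^*/2+la$ with $0\le l<n$. So the residue of $J_2$ is a combination of $n$ distinct exponentials in $v$ with nonzero coefficients. This is a contradiction, and $\int|b_n|^2=1$.

We return to general $N$. For $\phi$ supported on one word $\kappa$, define $\mathcal J\phi\in\mathcal H$ by

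$$\Delta^{1/2}\mathcal J\phi=\int\phi(y)\prod_A\big(\Delta_A^{1/2}\Psi_{\kappa_A}\big)(x_A,y_A)\,dy\qquad\text{on }\mathcal C .$$

The particles are labeled as in (6.3), and $\Delta_A$ is the weight of the block alone. We extend $\mathcal J\phi$ symmetrically in particles of equal charge, and by zero elsewhere. By the normalization just proved, $\|\mathcal J\phi\|\le\|\phi\|$. Summing over the finitely many words defines a bounded operator $\mathcal J$. We claim that

$$e^{it\mathcal E}\,\mathcal F_\pm\,\mathcal J\,e^{-it\mathcal E}\phi\to\phi\qquad(t\to\pm\infty)\tag{7.1}$$

for all $\phi\in L^2(\Omega_\pm)$.

By density we may take $\phi$ smooth and supported near a generic point of one word. We choose the support so small that, for $y$ in it, the other frequencies in (6.3) avoid those of the packet.

By nonstationary phase, the packet is rapidly decreasing unless the block centers, divided by $|t|$, lie in a fixed compact set of strictly decreasing vectors. Cut it off to that region, and cut the functions $b_n$ off to $[-R,R]$. On what remains, (6.3) and (2.1) hold with errors that are exponentially small in $|t|$.

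Now apply Fourier inversion in the block centers. For almost all $y$ in the support of $\phi$, the truncated left side of (7.1) tends to $\phi(y)\prod\int_{-R}^R|b_n|^2$. It is bounded in $L^2$, so it also converges weakly on that support. Letting $R\to\infty$, we see that the inner product of the left side of (7.1) with $\phi$ tends to $\|\phi\|^2$. Its norm is at most $\|\phi\|$, and (7.1) follows.

The range of $\mathcal F_\pm$ is closed and invariant under $e^{it\mathcal E}$. By (7.1) it is all of $L^2(\Omega_\pm)$. We have thus proved the following.

**THEOREM.** *Let $a,b>0$, $0<g<a+b/2$ and $0\le m\le N$, and let $\Psi_\kappa$ be given by (4.4).*

*i. The transforms $(\mathcal F_\pm f)(\kappa,y)=(f,\Psi_\kappa(\cdot,y))$ are unitary maps from $\mathcal H$ onto $L^2(\Omega_\pm)$.*

*ii. The difference operators $\hat H_1,\dots,\hat H_N$ are essentially self-adjoint on the wave packets, and their closures commute. Under $\mathcal F_\pm$ they become multiplication by $e_r(e^{-2\pi iv_1/b},\dots,e^{-2\pi iv_N/b})$, with $v=v(\kappa,y)$. The only bound clusters are the pairs $[n]$ with $1\le n<g/a$.*

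*iii. Let $\hat{\mathcal E}$ be the function of $\hat H_1,\dots,\hat H_N$ with eigenvalue $\mathcal E$. The wave operators*

$$\lim_{t\to\pm\infty}e^{it\hat{\mathcal E}}\mathcal Je^{-it\mathcal E}$$

*exist as strong limits on $L^2(\Omega_\pm)$ and equal $\mathcal F_\pm^{-1}$. The system is therefore asymptotically complete. The scattering operator $\mathcal F_+\mathcal F_-^{-1}$ is the product of the two-body amplitudes (4.5) along any sequence of exchanges that reverses the order of the rapidities.*

## 8. Concluding remarks

**8.1. The sine-Gordon model.** Take $g=b/2$, which (1.3) allows for all $a,b>0$. Put $\xi=2\pi a/b$ and $\theta=2\pi y/b$. For $h(v)=\cos(2\pi v/b)$, a soliton has energy $\cosh\theta$. The breather $[n]$ has energy

$$2\sin(n\xi/2)\cosh\theta,\qquad 1\le n<\pi/\xi .$$

This is the mass spectrum of Dashen, Hasslacher and Neveu [6], where $\xi=\pi\beta^2/(8\pi-\beta^2)$ in terms of the sine-Gordon coupling $\beta$.

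Now let $\theta$ denote a rapidity difference. The integral representation of $\log S$ gives

$$U=-\exp\Big(i\int_0^\infty\frac{\sin(k\theta)\,\sinh\frac12(\xi-\pi)k}{\sinh\frac12\xi k\ \cosh\frac12\pi k}\,\frac{dk}k\Big).$$

The reflection and transmission amplitudes in (4.5) become

$$\frac{i\sin(\pi^2/\xi)}{\sinh\frac\pi\xi(i\pi-\theta)}\,U\qquad\text{and}\qquad-\frac{\sinh(\pi\theta/\xi)}{\sinh\frac\pi\xi(i\pi-\theta)}\,U .$$

The difference equations of $S$ reduce $U_n$ to

$$U_n=(-1)^n\,\frac{\sinh\theta+i\cos\frac{n\xi}2}{\sinh\theta-i\cos\frac{n\xi}2}\ \prod_{l=1}^{n-1}\frac{\sin^2\big(\frac{(n-2l)\xi-\pi}4+\frac{i\theta}2\big)}{\sin^2\big(\frac{(n-2l)\xi-\pi}4-\frac{i\theta}2\big)} .$$

The last line of (4.5) is the fusion formula for the breather-breather amplitude.

The minus sign in the transmission amplitude and the sign $(-1)^n$ are matters of convention. To remove them, multiply $\Psi_\kappa$ by $-1$ for each pair in which an antisoliton precedes a soliton, and by $(-1)^n$ for each pair in which $[n]$ precedes a charged letter. All amplitudes are then those of Zamolodchikov and Zamolodchikov [20]. For $h(v)=-v^2$ the asymptotic states are ordered by rapidity, as in the field theory. The conjectured equality of bound states and scattering thus holds for all particle numbers and all $0<\beta^2<8\pi$.

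**8.2. The coupling range.** At $g=a+b/2$ the weight $\Delta$ acquires a zero where two opposite charges meet, and the mass $2\cos(\pi z_1/b)$ of the lightest pair vanishes. We make no claim at or beyond this point.

**8.3. The root system $BC_n$.** The hyperbolic versions of the operators in [7] describe particles on a half-line. The midpoint construction has an evident analogue for the affine root system $(C_n^\vee,C_n)$. We expect it to produce the boundary bound states and reflection matrices of the sine-Gordon model, but we have not carried this out.
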